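# One cannot hear the winding number at the critical Hölder exponent 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any two integers $d,d'$ we construct maps $f,g\in C^{0,1/3}(\mathbb T;\mathbb S^1)$ of degrees $d$ and $d'$ such that $\hat g(n)=\pm\hat f(n)$ for every $n$. The regularity is optimal. This settles all cases of Brezis's Open Problem 5.5, disproves the conjecture that the Fourier moduli determine the degree in every $W^{1/p,p}$, and answers a question of Bourgain and Kozma about signs. We also construct $C^{0,1/3}$ maps of every degree with $|\hat f(n)|=|\hat f(-n)|$ for all $n$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\hat f(n)=\frac1{2\pi}\int_{\mathbb T}f(x)e^{-inx}dx$. For $f\in H^{1/2}(\mathbb T;\mathbb S^1)$, Brezis's formula reads
$$\deg f=\sum_{n\in\mathbb Z}n|\hat f(n)|^2 .$$
The degree is defined for all continuous maps, and even for VMO maps [BN]. This includes the spaces $W^{s,p}$ with $sp\ge1$. Brezis [B1] asked how far beyond $H^{1/2}$ the sequence $(|\hat f(n)|)$ determines it. We say that *the degree is audible* in a class of circle-valued maps if any two maps of the class with the same Fourier moduli have the same degree.

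### Previous results

Kahane [Ka] proved that the degree is audible in $C^{0,\alpha}$ for $\alpha>1/3$. Brezis [B1] extended this by showing that
$$\deg f=\lim_{h\to0}\sum_n|\hat f(n)|^2\,\frac{\sin nh}{h}\qquad\text{for all }f\in W^{1/3,3}(\mathbb T;\mathbb S^1).\tag{1.1}$$

Bourgain and Kozma [BK] proved that the degree is not audible among continuous maps. Their bound on the modulus of continuity of their examples decays like the inverse of a tower function. They recorded the conjecture that the degree is audible in $W^{1/p,p}$ for every $p$. They also asked whether their conclusion $|\hat f(n)|=|\hat g(n)|$ can be strengthened to $\hat f(n)=\pm\hat g(n)$.

Brezis's Open Problem 5.5 in [B2] asks whether the degree is audible in $W^{1/p,p}$ for $p>3$, or in $C^{0,\alpha}$ for $0<\alpha\le1/3$.

In these spaces only linear summation formulas had been excluded. Korevaar [Ko] had shown that two classical summation methods fail for continuous maps, and Kahane [Ka] showed that (1.1) fails in $C^{0,1/3}$. Cieszyński [C] proved that no summation process $\sum_n n\sigma_{n,\varepsilon}|\hat f(n)|^2$ recovers the degree on all of $C^{0,\alpha}$ when $\alpha<1/3$. Frank and Ivanisvili [FI] proved the same for $\alpha=1/3$. These two papers settle Brezis's Open Problem 5.6, and both state that they leave Problem 5.5 open.

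### New results

**Theorem 1.** *For all $d,d'\in\mathbb Z$ there are $f,g\in C^{0,1/3}(\mathbb T;\mathbb S^1)$, with real Fourier coefficients, such that*
$$\deg f=d,\qquad \deg g=d',\qquad \hat g(n)=\pm\hat f(n)\quad\text{for every }n\in\mathbb Z .$$

**Theorem 2.** *For every $d\in\mathbb Z$ there is $f\in C^{0,1/3}(\mathbb T;\mathbb S^1)$ such that*
$$\deg f=d,\qquad|\hat f(n)|=|\hat f(-n)|\quad\text{for every }n\in\mathbb Z .$$

Together with the arguments of Kahane and Brezis, Theorem 1 locates the threshold of audibility exactly. For a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ with $\omega(0+)=0$, let $C^\omega$ be the class of maps whose modulus of continuity is $O(\omega)$.

**Corollary 3.**

(a) *The degree is audible in $C^\omega$ if and only if $\liminf_{h\to0}\omega(h)/h^{1/3}=0$. In particular, it is audible in $C^{0,\alpha}$ if and only if $\alpha>1/3$.*

(b) *Let $0<s<1<p<\infty$ and $sp\ge1$. The degree is audible in $W^{s,p}$ if and only if $s\ge1/3$. In particular, it is audible in $W^{1/p,p}$ if and only if $p\le3$.*

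Thus Problem 5.5 has a negative answer in all its cases. Theorem 1 also implies the main theorems of [C] and [FI]: every rule based on the Fourier moduli, linear or not, errs by at least $|d-d'|/2$ on one of two fixed maps.

Brezis's Problems 5.7 and 5.8 allow the summation process to depend on the map. Cieszyński observed that the degree can then be recovered for trivial reasons, and Frank and Ivanisvili asked for a meaningful variant with structural restrictions on the process. A natural restriction, satisfied by the methods of Korevaar and Kahane, is $\sigma_{n,\varepsilon}=\sigma_{-n,\varepsilon}$. On the map of Theorem 2 with $d=1$, every such process returns $0$ identically.

### The idea

If two functions $u$ and $w$ have disjoint spectra, then the Fourier coefficients of $w+iu$ and $w-iu$ agree up to sign. Take for $u$ a dyadic lacunary sine series with amplitudes $a_j$, and let $w=\sqrt{1-u^2}$. Disjointness of the spectra is then only one equation per dyadic scale. To leading order this equation is $a_{j-1}^2=2a_ja_{j+1}$, and it is solved by $a_j=2^{-j/3}$.

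To make $w+iu$ wind, one would have to change the branch of the square root at $u=\pm1$, which destroys the Hölder exponent. We avoid this by letting $w\pm iu$ be only the *averages* of $f$ and $g$ over $P$ translates, where $P$ is a large prime. Using quadratic residues, we find a smooth way to make one translate perform an extra turn while all Fourier moduli outside $P\mathbb Z$ remain matched. This changes $w$ by $O(1/P)$, and a fixed point argument absorbs the change.

The series $\sum2^{-j/3}\sin2^jx$ is the one Kahane used in [Ka]. The leading-order equation has the form of the stationary dyadic model of turbulence, and $2^{-j/3}$ is its Kolmogorov solution (see [CFP]). The three-valued vectors of Section 3 are in the spirit of Björck's sequences [Bj].

Beyond calculus, the proofs of Theorems 1 and 2 use only the value of the quadratic Gauss sum, the infinitude of primes congruent to $1$ and to $3$ modulo $4$, and the Schauder–Tychonoff fixed point theorem.

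## 2. Reduction to two propositions

Throughout the paper,
$$J=[-0.9,\,0.9],\qquad \tau=\frac1{\sqrt2},\qquad \Phi(t)=\sqrt{1-t^2},\qquad E(t)=\Phi(t)+it .$$
We call a function $\Psi:J\to\mathbb R$ *$M$-admissible* if
$$\Psi\text{ is even},\qquad\|\Psi\|_{C^3(J)}\le M,\qquad\int_{-\tau}^{\tau}\Psi(t)\,dt\ge1 .$$

For an odd prime $P$, let $\chi$ be the Legendre symbol modulo $P$, with $\chi(0)=0$. For a vector $(F_k)_{k\in\mathbb Z/P}$, write
$$\tilde F_n=\frac1P\sum_{k\in\mathbb Z/P}F_k\,e^{-2\pi ink/P}.$$
We treat two cases at once, and define a constant $\nu$ in each:

- **Case I:** $P\equiv3\pmod4$ and $\nu=1$. This case gives Theorem 1.
- **Case II:** $P\equiv1\pmod4$ and $\nu=-i$. This case gives Theorem 2.

**Proposition 4.** *There is a constant $M$ with the following property. For every sufficiently large prime $P$ there are an $M$-admissible function $\Psi$ and smooth maps $F_k,G_k:J\to\mathbb S^1$, $k\in\mathbb Z/P$, such that:*

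(i) *$F_k(t)=E(t)$ and $G_k(t)=\overline{E(t)}$ for $t=\pm\tau$ and all $k$.*

(ii) *$\tilde F_0(t)=\Phi(t)-\frac1P\Psi(t)+it$ and $\tilde G_0(t)=\Phi(t)-\frac1P\Psi(t)-it$.*

(iii) *$\tilde G_n(t)=\nu\chi(n)\tilde F_n(t)$ whenever $P\nmid n$.*

(iv) *On $[-\tau,\tau]$, the closed curves $F_k/E$ and $G_k/\overline E$ have winding number $0$ for $k\ne0$. The curve $F_0/E$ has winding number $-1$. In Case I, the curve $G_0/\overline E$ has winding number $0$.*

(v) *In Case I, $F_{-k}(-t)=\overline{F_k(t)}$ and $G_{-k}(-t)=\overline{G_k(t)}$. In Case II, $G_k=\overline{F_k}$.*

**Proposition 5.** *For every $M$ there is $\varepsilon_0>0$ with the following property. Let $0<\varepsilon<\varepsilon_0$ and let $\Psi$ be $M$-admissible. Then there are an odd function $u\in C^{0,1/3}(\mathbb T;J)$ and a point $b\in(0,\pi/2)$ with $u(b)=\tau$ such that the function*
$$w(y)=\Phi(u(y))-\varepsilon\,\mathbf 1_{[-b,b]}(y)\,\Psi(u(y)),\qquad -\pi\le y\le\pi,\tag{2.1}$$
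*satisfies $\hat u(l)\hat w(l)=0$ for all $l\in\mathbb Z$.*

### Proof of Theorems 1 and 2

Take a large prime $P$ in the relevant class modulo $4$. Apply Proposition 4, and then Proposition 5 with $\varepsilon=1/P$. For $k\in\mathbb Z/P$ put
$$\big(f_k(y),g_k(y)\big)=\begin{cases}\big(F_k(u(y)),\,G_k(u(y))\big),&|y|\le b,\\[1mm] \big(E(u(y)),\,\overline{E(u(y))}\big),&b\le|y|\le\pi .\end{cases}$$
The two definitions agree at $y=\pm b$ by (i), because $u(\pm b)=\pm\tau$. Since $u(\pm\pi)=0$, all the functions $f_k,g_k$ equal $1$ at $y=\pm\pi$. Hence
$$f\Big(\frac{y+2\pi k}P\Big)=f_k(y),\qquad g\Big(\frac{y+2\pi k}P\Big)=g_k(y)\qquad(|y|\le\pi)$$
define continuous maps $\mathbb T\to\mathbb S^1$. They are of class $C^{0,1/3}$ on each of finitely many closed arcs covering $\mathbb T$, and therefore on $\mathbb T$.

*Fourier coefficients.* A change of variables gives
$$\hat f(n)=\frac1{2\pi}\int_{-\pi}^{\pi}\tilde f_n(y)\,e^{-iny/P}\,dy,$$
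and likewise for $g$.

Suppose $P\nmid n$. Then $\tilde g_n(y)=\nu\chi(n)\tilde f_n(y)$ for $|y|\le b$ by (iii), and both sides vanish for $|y|>b$. Thus
$$\hat g(n)=\nu\chi(n)\hat f(n)\qquad(P\nmid n).\tag{2.2}$$

By (ii) and (2.1), $\tilde f_0=w+iu$ and $\tilde g_0=w-iu$ on all of $[-\pi,\pi]$. So $\hat f(Pl)=\hat w(l)+i\hat u(l)$ and $\hat g(Pl)=\hat w(l)-i\hat u(l)$. Since $\hat u(l)\hat w(l)=0$, we get
$$\hat g(Pl)=\pm\hat f(Pl)\qquad(l\in\mathbb Z).\tag{2.3}$$

*Degrees.* The map $x\mapsto E(u(Px))$ takes values in the right half-plane, so it has degree $0$. The quotient $f(x)/E(u(Px))$ equals $1$ outside the $P$ arcs on which $|y|\le b$. On the $k$-th arc it is $(F_k/E)(u(y))$. The path $u|_{[-b,b]}$ joins $-\tau$ to $\tau$ in the interval $J$, so it is homotopic in $J$, with fixed endpoints, to the straight path. By (iv), $\deg f=-1$. In Case I the same argument gives $\deg g=0$.

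*Conclusion in Case I.* By (v) and the oddness of $u$, we have $f(-x)=\overline{f(x)}$ and $g(-x)=\overline{g(x)}$. So the Fourier coefficients are real. With (2.2) and (2.3), this proves Theorem 1 for $(d,d')=(-1,0)$. For general $d\neq d'$, set $m=d'-d$ and use $e^{id'x}f(mx)$ and $e^{id'x}g(mx)$. For $d=d'$, take both maps equal to $e^{idx}$.

*Conclusion in Case II.* By (v), $g=\overline f$. Hence (2.2) and (2.3) give $|\hat f(-n)|=|\hat g(n)|=|\hat f(n)|$. The map $x\mapsto f(-dx)$ proves Theorem 2. ∎

## 3. Proof of Proposition 4

### Step 1. Two auxiliary functions

For the moment let $\varepsilon$ be a small real parameter, and let $\theta\in\mathbb R$. Consider the system
$$\xi^2+2\xi\sqrt{1-\varepsilon\zeta^2\cos^22\theta}=\varepsilon\zeta^2,\qquad \zeta^2+2\zeta\sqrt{1-\varepsilon\xi^2\cos^22\theta}=\varepsilon\xi^2$$
for real unknowns $\xi,\zeta$. It depends on $(\varepsilon,\theta)$ only through the two small parameters $\varepsilon$ and $\varepsilon\cos^22\theta$.

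When these parameters vanish, $(-2,0)$ and $(-2,-2)$ are solutions. The Jacobian matrix $\operatorname{diag}(2\xi+2,2\zeta+2)$ is invertible at both. By the implicit function theorem, each of them continues to a smooth function $(\xi,\zeta)$ of the two parameters. We use the continuation of $(-2,0)$ in Case I and that of $(-2,-2)$ in Case II. In Case II, symmetry and local uniqueness give $\xi=\zeta$.

Put $X=\xi\cos2\theta$ and $Y=\zeta\cos2\theta$. These are smooth functions of $(\varepsilon,\theta)$ for small $|\varepsilon|$ and all $\theta$. They are even in $\theta$, vanish at $\theta=\pm\pi/4$, and satisfy
$$X^2+2X\cos2\theta\,\sqrt{1-\varepsilon Y^2}=\varepsilon Y^2,\qquad Y^2+2Y\cos2\theta\,\sqrt{1-\varepsilon X^2}=\varepsilon X^2.\tag{3.1}$$

### Step 2. Unimodular vectors

For $\varepsilon=1/P$ define
$$\begin{aligned}
F^\circ_k(\theta)&=e^{i\theta}\Big(\sqrt{1-\varepsilon Y^2}+i\sqrt\varepsilon\,Y\chi(k)\Big)+e^{-i\theta}X\,\mathbf 1_{k=0},\\
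G^\circ_k(\theta)&=e^{-i\theta}\Big(\sqrt{1-\varepsilon X^2}-i\sqrt\varepsilon\,X\chi(-k)\Big)+e^{i\theta}Y\,\mathbf 1_{k=0}.
\end{aligned}\tag{3.2}$$
These numbers have modulus $1$. For $k\neq0$ this is clear, and for $k=0$ it is exactly (3.1).

Gauss's formula states that, for $P\nmid n$, the sum $\sum_k\chi(k)e^{2\pi ink/P}$ equals $i\sqrt P\,\chi(n)$ in Case I and $\sqrt P\,\chi(n)$ in Case II. In both cases, therefore,
$$-i\sqrt\varepsilon\sum_k\chi(-k)e^{-2\pi ink/P}=\nu\chi(n),\qquad i\sqrt\varepsilon\sum_k\chi(k)e^{-2\pi ink/P}=\bar\nu\chi(n).$$
The second identity is the complex conjugate of the first. It follows that, for $P\nmid n$,
$$\begin{aligned}
\tilde F^\circ_n&=\varepsilon\big(\bar\nu\chi(n)e^{i\theta}Y+e^{-i\theta}X\big),\\
\tilde G^\circ_n&=\varepsilon\big(\nu\chi(n)e^{-i\theta}X+e^{i\theta}Y\big)=\nu\chi(n)\tilde F^\circ_n .
\end{aligned}\tag{3.3}$$

Since $\sum_k\chi(k)=0$, the means $\tilde F^\circ_0$ and $\tilde G^\circ_0$ are
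$$m_F=e^{i\theta}\sqrt{1-\varepsilon Y^2}+\varepsilon e^{-i\theta}X,\qquad m_G=e^{-i\theta}\sqrt{1-\varepsilon X^2}+\varepsilon e^{i\theta}Y.$$
These expressions are smooth in $(\varepsilon,\theta)$ for all small real $\varepsilon$. By (3.1),
$$|m_F|^2=|m_G|^2=1-\varepsilon(1-\varepsilon)(X^2+Y^2)=:r^2,\qquad r>0.\tag{3.4}$$

### Step 3. Normalization

Define $\mu$ and $\lambda$ by
$$\mu+\lambda=\theta+\operatorname{Arg}(e^{-i\theta}m_F),\qquad\mu-\lambda=-\theta+\operatorname{Arg}(e^{i\theta}m_G),$$
where the arguments are taken near $0$. Then $m_F=re^{i(\mu+\lambda)}$ and $m_G=re^{i(\mu-\lambda)}$.

The functions $r,\mu,\lambda$ are smooth in $(\varepsilon,\theta)$. Replacing $\theta$ by $-\theta$ conjugates $m_F$ and $m_G$, so $r$ is even in $\theta$ while $\mu$ and $\lambda$ are odd. Moreover, $(r,\mu,\lambda)=(1,0,\theta)$ if $\varepsilon=0$ or $\theta=\pm\pi/4$.

On the interval $|\theta|\le1.3$, the odd function $t=r\sin\lambda$ is a smooth perturbation of $\sin\theta$. Note that $1.3<\pi/2$ and $\sin1.3>0.9$. For small $|\varepsilon|$ this function therefore has an inverse $\theta=\theta(\varepsilon,t)$, defined for $t$ in a fixed neighbourhood of $J$. The inverse is jointly smooth, odd in $t$, and satisfies
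$$\theta(0,t)=\arcsin t,\qquad\theta(\varepsilon,\pm\tau)=\pm\pi/4 .$$
Evaluating at $\theta=\theta(1/P,t)$, we set
$$F_k(t)=e^{-i\mu}F^\circ_k(\theta),\qquad G_k(t)=e^{-i\mu}G^\circ_k(\theta).$$

### Step 4. Verification

Property (i) holds because $X=Y=\mu=0$ at $\theta=\pm\pi/4$. Property (iii) follows from (3.3). Property (v) follows from (3.2) and the parities above: $\chi$ is odd in Case I, whereas $\chi$ is even and $X=Y$ in Case II.

Next, $\tilde F_0=re^{i\lambda}=\sqrt{r^2-t^2}+it$, and $\tilde G_0$ is its conjugate. By (3.4), property (ii) holds with
$$\Psi(t)=\frac{(1-\varepsilon)(X^2+Y^2)}{\sqrt{1-t^2}+\sqrt{r^2-t^2}} .$$
This function is even in $t$, and it is smooth in $(\varepsilon,t)$ up to and including $\varepsilon=0$. Its $C^3(J)$ norm is thus bounded independently of $P$.

At $\varepsilon=0$ we have $X=-2\cos2\theta$, with $Y=0$ in Case I and $Y=X$ in Case II. So at $\varepsilon=0$,
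$$\int_{-\tau}^\tau\Psi\,dt=\frac12\int_{-\pi/4}^{\pi/4}(X^2+Y^2)\,d\theta=\begin{cases}\pi/2&\text{in Case I},\\ \pi&\text{in Case II}.\end{cases}$$
Hence $\Psi$ is $M$-admissible for some fixed $M$ and all large $P$.

Finally, let $P\to\infty$. Uniformly in $t$ and in $k\neq0$, the curves $F_k/E$ and $G_k/\overline E$ tend to $1$. In Case I, so does $G_0/\overline E$. Also, uniformly in $t$,
$$\frac{F_0}{E}\longrightarrow1-2e^{-2i\theta}\cos2\theta=-e^{-4i\theta},\qquad\theta=\arcsin t .$$
On $[-\tau,\tau]$ this limit is a closed curve of winding number $-1$. This proves (iv) for large $P$. ∎

## 4. Nonlinear functions of a lacunary series

Write
$$c_N[h]=\frac1\pi\int_{-\pi}^\pi h(y)\cos Ny\,dy .$$
Let $K\ge1$ be an integer, let $N_j=2^jK$, and let
$$V(y)=\sum_{j\ge0}a_j\sin N_jy,\qquad a_j\in\mathbb R,\quad|a_j|\le4\cdot2^{-j/3}.\tag{4.1}$$
Then $\sum|a_j|\le20$. Also $V\in C^{0,1/3}(\mathbb T)$, because
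$$|V(y+h)-V(y)|\le4\sum_j2^{-j/3}\min(2,N_j|h|)\le C(K|h|)^{1/3}.$$

The equation $2^k+2^l=2^j$ forces $k=l=j-1$, and the equation $2^k-2^l=2^j$ forces $(k,l)=(j+1,j)$. Therefore $q_j:=c_{N_j}[V^2]$ is given by
$$q_0=a_0a_1,\qquad q_j=a_ja_{j+1}-\tfrac12a_{j-1}^2\quad(j\ge1).\tag{4.2}$$
In particular $|q_j|\le C2^{-2j/3}$.

The next lemma says that, at the frequencies $N_j$, any smooth function of $(y,V)$ behaves like a constant multiple of $V^2$.

**Lemma 6.** *Let $H\in C^3([-\pi,\pi]\times[-20,20])$, let $I\subset[-\pi,\pi]$ be an interval, and put*
$$\kappa=\frac1{4\pi}\int_I\partial_v^2H(y,V(y))\,dy .$$
*Then, with an absolute constant $C$,*
$$\left|\frac1\pi\int_IH(y,V(y))\cos N_jy\,dy-\kappa\,q_j\right|\le C\,\|H\|_{C^3}\,2^{-3j/4}\qquad(j\ge0).$$

*Proof.* We may assume $\|H\|_{C^3}\le1$. Let $m=\lfloor3j/4\rfloor$. Split $V=S+T$, where $S$ contains the terms of index less than $m$ and $T$ contains the others. Then
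$$|S'|\le CK2^{2m/3},\qquad|S''|\le CK^22^{5m/3},\qquad\sum_{k\ge m}|a_k|\le C2^{-m/3}.$$
By Taylor's formula,
$$H(y,V)=h_0+h_1T+h_2T^2+O(2^{-m}),\qquad h_i(y)=\frac1{i!}\,\partial_v^iH(y,S(y)).$$
The remainder contributes $O(2^{-3j/4})$ to the integral.

For $i=0,1,2$ we have $|h_i|\le C$ and $|h_i'|\le CK2^{2m/3}$. One integration by parts, with the boundary terms included, gives
$$\Big|\int_Ih_i(y)\,e^{iNy}\,dy\Big|\le\frac{CK2^{2m/3}}{|N|}\qquad(N\neq0).\tag{4.3}$$

*The term $h_0$.* We have $|h_0''|\le CK^22^{5m/3}$. Two integrations by parts give
$$\Big|\int_Ih_0\cos N_jy\,dy\Big|\le\frac C{N_j}+\frac{CK^22^{5m/3}}{N_j^2}\le C\big(2^{-j}+2^{5m/3-2j}\big)\le C2^{-3j/4}.$$

*The term $h_1T$.* We have
$$T\cos N_jy=\frac12\sum_{k\ge m}a_k\big[\sin(N_k+N_j)y+\sin(N_k-N_j)y\big].$$
The second sine vanishes identically when $k=j$. Every other frequency has absolute value at least $N_j/2$. By (4.3), the contribution of this term is at most
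$$C2^{-m/3}\,2^{2m/3-j}\le C2^{-3j/4}.$$

*The term $h_2T^2$.* The function $T^2\cos N_jy$ has its frequencies in $N_m\mathbb Z$, and its Fourier coefficients have $\ell^1$ norm at most $C2^{-2m/3}$. By (4.3), the nonzero frequencies contribute at most
$$C2^{-2m/3}\cdot\frac{K2^{2m/3}}{N_m}=C2^{-m}\le C'2^{-3j/4}.$$
Since $m\le\max(j-1,0)$, all the terms of $V$ that occur in $q_j$ belong to $T$. The mean of $T^2\cos N_jy$ is therefore $q_j/2$. Its contribution is
$$\frac{q_j}{4\pi}\int_I\partial_v^2H(y,S(y))\,dy=\kappa q_j+O\big(2^{-2j/3}\,2^{-m/3}\big),$$
and this last error is also $O(2^{-3j/4})$. ∎

## 5. Proof of Proposition 5

Choose an integer $K\equiv2\pmod4$ with $|K-\frac23\log_2(1/\varepsilon)|\le2$, and let $N_j=2^jK$. Thus
$$\varepsilon\asymp2^{-3K/2}.\tag{5.1}$$
Our unknown is a point $(\rho,b,z)$, with $z=(z_j)_{j\ge0}$, of the set
$$\mathcal Q=[0.45,\,0.55]\times[0,\pi/2]\times[-1,1]^{\mathbb N_0}.$$
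With the product topology, $\mathcal Q$ is a compact convex subset of a locally convex space. We put $z_{-1}=0$.

In this section constants depend only on $M$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\varepsilon\to0$, uniformly in $\Psi$, in the point of $\mathcal Q$, and in the index $j$. We always assume that $\varepsilon$ is small enough.

### Step 1. The ansatz

Put
$$A=\frac{2\rho}{1+\rho^2}\in[0.74,\,0.85],\qquad u_0(y)=A\sin y,$$
$$\beta=c_K[\Phi(u_0)],\qquad\gamma=-\frac1{4\pi}\int_{-\pi}^\pi\Phi''(u_0)\,dy .$$
Since $\Phi''(t)=-(1-t^2)^{-3/2}$, we have $\frac12\le\gamma\le C$.

To estimate $\beta$, note that
$$\Phi(u_0)=\frac{(1+\rho^2e^{2iy})^{1/2}\,(1+\rho^2e^{-2iy})^{1/2}}{1+\rho^2}.$$
The binomial series then gives, for $m\ge1$,
$$c_{2m}[\Phi(u_0)]=\frac{2\rho^{2m}}{1+\rho^2}\sum_{l\ge0}\binom{1/2}{m+l}\binom{1/2}{l}\rho^{4l}.$$
The numbers $\big|\binom{1/2}l\big|$ are decreasing and at most $1$, and $\sum_{l\ge1}\rho^{4l}<\frac12$. So the last sum is $\binom{1/2}m$ times a number in $[\frac12,\frac32]$.

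Now $\binom{1/2}m$ has sign $(-1)^{m-1}$ and size $\asymp m^{-3/2}$, and $K/2$ is odd. We conclude that
$$\beta>0,\qquad\beta\asymp K^{-3/2}\rho^K,\qquad\sum_{j\ge1}2^j\big|c_{N_j}[\Phi(u_0)]\big|\le C\sum_{j\ge1}2^j\rho^{2^jK}=o(1)\,\beta.\tag{5.2}$$

Set $\eta=\sqrt{\beta/\gamma}$. Since $2^{-3/2}<0.45$, the estimates (5.1) and (5.2) give
$$\eta=o(1),\qquad\varepsilon/\eta^2=o(1).\tag{5.3}$$
In particular we may assume that $20\eta\le0.02$. Define
$$a_j=2^{1/6-j/3}e^{z_j},\qquad V(y)=\sum_{j\ge0}a_j\sin N_jy,\qquad u=u_0-\eta V .$$
Since $2^{1/6}e<4$, the bound in (4.1) holds. So $u$ is odd, belongs to $C^{0,1/3}$, and satisfies $|u|\le0.87$.

Define $w$ by (2.1). This function is even, and the spectrum of $u$ is $\{\pm1\}\cup\{\pm N_j:j\ge0\}$. It therefore suffices to find a point of $\mathcal Q$, with $0<b<\pi/2$, at which
$$u(b)=\tau,\qquad c_1[w]=0,\qquad c_{N_j}[w]=0\quad(j\ge0).\tag{5.4}$$

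The function $V$ depends continuously on the point of $\mathcal Q$ in the uniform norm. Hence $w$ depends continuously on it in $L^1$, and each $c_N[w]$ is a continuous function on $\mathcal Q$.

Taylor's formula gives
$$w=\Phi(u_0)-\eta\,\Phi'(u_0)V+\tfrac12\eta^2\,\Phi''(u_0)V^2+\eta^3R(y,V)-\varepsilon\,\mathbf 1_{[-b,b]}\,\Psi(u_0-\eta V),\tag{5.5}$$
where
$$R(y,v)=-\frac{v^3}2\int_0^1(1-\theta)^2\,\Phi'''\big(u_0(y)-\theta\eta v\big)\,d\theta .$$
Both $R(y,v)$ and $\Psi(u_0(y)-\eta v)$ have $C^3$ norm at most $C$ on $[-\pi,\pi]\times[-20,20]$.

### Step 2. The frequencies $N_j$

We compute the contribution of each term of (5.5) to $\eta^{-2}c_{N_j}[w]$.

By (5.2), the first term contributes $\gamma$ if $j=0$, and $o(1)2^{-j}$ if $j\ge1$.

The second term contributes $0$. Indeed, $K$ is even, so $V$ and $\cos N_jy$ have period $\pi$, while $\Phi'(u_0)$ changes sign under $y\mapsto y+\pi$.

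For the third term, observe that $V^2\cos N_jy$ has period $2\pi/K$. We may thus replace $\frac12\Phi''(u_0)$ by the average of its $K$ translates by multiples of $2\pi/K$. This average is $-\gamma+h_K(y)$, where $h_K$ is the part of the Fourier series of $\frac12\Phi''(u_0)$ with frequencies in $K\mathbb Z\setminus\{0\}$. Each derivative of $\Phi''(u_0)$ is bounded uniformly in $\rho$, so $\|h_K\|_{C^3}=o(1)$. The third term contributes $-\gamma q_j+c_{N_j}[h_KV^2]$.

We treat $h_KV^2$ and the last two terms of (5.5) by applying Lemma 6 twice, to
$$\begin{aligned}
H_1(y,v)&=h_K(y)v^2+\eta R(y,v)&&\text{with }I=[-\pi,\pi],\\
H_2(y,v)&=-\varepsilon\eta^{-2}\,\Psi(u_0(y)-\eta v)&&\text{with }I=[-b,b].
\end{aligned}$$
By (5.3), both functions have $C^3$ norm $o(1)$. Let $\kappa_1,\kappa_2$ be the corresponding constants from the lemma, and let $\gamma_*=\gamma-\kappa_1-\kappa_2$. Then $\gamma_*$ does not depend on $j$, it is continuous on $\mathcal Q$, and $\gamma_*=\gamma+o(1)$. Altogether,
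$$\eta^{-2}c_{N_j}[w]=\gamma_*\big(\mathbf 1_{j=0}-q_j\big)+o(1)\,2^{-3j/4}.$$

By (4.2), the definition of $a_j$, and the convention $z_{-1}=0$,
$$\mathbf 1_{j=0}-q_j=2^{-2j/3}\big(e^{2z_{j-1}}-e^{z_j+z_{j+1}}\big)\qquad(j\ge0).$$
Since $e^{2z_{j-1}}\ge e^{-2}$ and $\frac34-\frac23=\frac1{12}$, we can absorb the error into the first exponential:
$$c_{N_j}[w]=\gamma_*\eta^2\,2^{-2j/3}\Big(e^{2z_{j-1}+\ell_j}-e^{z_j+z_{j+1}}\Big),\qquad|\ell_j|\le o(1)\,2^{-j/12}.\tag{5.6}$$
This identity defines the real numbers $\ell_j$, and it shows that each of them is a continuous function on $\mathcal Q$.

### Step 3. The frequency $1$

We claim that at every point of $\mathcal Q$ with $u(b)=\tau$,
$$c_1[w]<0\quad\text{if }\rho=0.45,\qquad\qquad c_1[w]>0\quad\text{if }\rho=0.55.\tag{5.7}$$

We have $\pi A\,c_1[w]=\int_{-\pi}^\pi w\,u_0'\,dy$, and we insert (5.5).

- The first term gives the integral of the derivative of a periodic function, which is $0$.
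- By termwise integration by parts and (5.2), the second term gives
$$-\eta\int_{-\pi}^\pi\big(\Phi(u_0)\big)'\,V\,dy=\pi\eta\sum_{j\ge0}a_jN_j\,c_{N_j}[\Phi(u_0)]=\pi K\eta\beta\,\big(a_0+o(1)\big).$$
- The third term gives $0$, because the integrand changes sign under $y\mapsto y+\pi$.
- The fourth term gives $O(\eta^3)$. This is $o(1)K\eta\beta$, because $\eta^2\asymp\beta$ and $K\to\infty$.
- Since $u_0(b)=\tau+O(\eta)$, the fifth term gives
$$-\varepsilon\int_{-b}^b\Psi(u_0)\,u_0'\,dy+O(\varepsilon\eta)=-\varepsilon\Big(\int_{-\tau}^\tau\Psi+o(1)\Big).$$

Thus
$$\frac{\pi A}{\varepsilon}\,c_1[w]=\pi\big(a_0+o(1)\big)\frac{K\eta\beta}\varepsilon-\int_{-\tau}^\tau\Psi+o(1).$$
Here $a_0\asymp1$ and $1\le\int_{-\tau}^\tau\Psi\le2M$. By (5.1) and (5.2),
$$\frac{K\eta\beta}\varepsilon\asymp K^{-5/4}\,(2\rho)^{3K/2}.$$
This tends to $0$ for $\rho=0.45$ and to $\infty$ for $\rho=0.55$, which proves (5.7).

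### Step 4. The fixed point

Define continuous functions on $\mathcal Q$ by
$$\delta_j=\frac12\sum_{m\ge0}\Big(-\frac12\Big)^m\ell_{j+m}\qquad(j\ge0).$$
They satisfy
$$2\delta_j+\delta_{j+1}=\ell_j,\qquad\sum_j|\delta_j|\le\sum_j|\ell_j|\le1,\tag{5.8}$$
where the last inequality follows from (5.6).

Consider the map $(\rho,b,z)\mapsto(\rho',b',z')$ defined as follows. The number $\rho'$ is the point of $[0.45,0.55]$ nearest to $\rho-c_1[w]$, and
$$b'=\arcsin\frac{\tau+\eta V(b)}A,\qquad z'_j=\delta_0+\dots+\delta_j .$$
Since $|\eta V|\le0.02$ and $A\ge0.74>\tau+0.02$, we have $b'\in(0,\pi/2)$. By (5.8), $|z_j'|\le1$. So this is a continuous map of $\mathcal Q$ into itself. By the Schauder–Tychonoff theorem it has a fixed point. We check (5.4) at that point.

First, $b'=b$ gives $0<b<\pi/2$ and $A\sin b-\eta V(b)=\tau$. That is, $u(b)=\tau$.

Second, (5.7) now applies, and it shows that $\rho'\ne\rho$ if $\rho$ is an endpoint of $[0.45,0.55]$. So $\rho$ is an interior point, and $\rho'=\rho$ forces $c_1[w]=0$.

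Third, $z'=z$ gives $z_j-z_{j-1}=\delta_j$ for all $j\ge0$. By (5.8),
$$z_j+z_{j+1}-2z_{j-1}=2\delta_j+\delta_{j+1}=\ell_j .$$
By (5.6), $c_{N_j}[w]=0$ for all $j\ge0$.

This proves Proposition 5, and completes the proof of Theorems 1 and 2. ∎

## 6. Proof of Corollary 3

We have $C^{0,1/3}\subset C^\omega$ if $\liminf_{h\to0}\omega(h)/h^{1/3}>0$, and $C^{0,1/3}\subset W^{s,p}$ if $s<1/3$. In these cases Theorem 1 shows that the degree is not audible.

For the converse we recall Kahane's argument. Let $f=e^{i\varphi}$ with $\varphi:\mathbb R\to\mathbb R$ continuous, and write $\Delta_hf=f(\cdot+h)-f$. The mean of $\Delta_h\varphi$ over a period is $h\deg f$. For small $h$ we have $|\Delta_h\varphi|\le\frac\pi2|\Delta_hf|$. By Parseval's identity,
$$\sum_n|\hat f(n)|^2\sin nh=\frac1{2\pi}\int_{\mathbb T}\sin(\Delta_h\varphi)\,dx=h\deg f+O\big(\|\Delta_hf\|_3^3\big).$$
Hence any two continuous maps $f,g$ with the same Fourier moduli satisfy
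$$|\deg f-\deg g|\le C\liminf_{h\to0^+}\frac{\|\Delta_hf\|_3^3+\|\Delta_hg\|_3^3}h.\tag{6.1}$$
This completes the proof of (a).

For (b), let $s\ge1/3$. Suppose first that $sp=1$. Then $p\le3$, so bounded functions in $W^{1/p,p}$ belong to $W^{1/3,3}$. Brezis's formula (1.1) shows that the degree is audible.

Suppose now that $sp>1$. Then maps $f,g\in W^{s,p}$ are continuous, and
$$\int_0^1h^{-sp}\big(\|\Delta_hf\|_p^p+\|\Delta_hg\|_p^p\big)\,\frac{dh}h<\infty .$$
So $\|\Delta_hf\|_p+\|\Delta_hg\|_p=o(h^s)$ along some sequence $h\to0$. For circle-valued maps, $\|\Delta_hf\|_3^3\le C\|\Delta_hf\|_p^{\min(p,3)}$. Since $s\min(p,3)\ge1$, the right side of (6.1) vanishes. ∎
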